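# Optimal heat-semigroup discretizations of the spectral fractional Laplacian and the Braess–Hackbusch conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The heat-semigroup formula expresses fractional powers of the Laplacian through the values of a heat flow. We determine how accurate a discretization that uses $N$ such values can be. The question reduces to the best weighted approximation of $x^{-\alpha}$ on $[1,\infty)$ by exponential sums, for which we obtain exact asymptotics, including the leading constant. For $1/x$ the best error is asymptotic to $10.22\ldots N^{1/4}e^{-\pi\sqrt{2N}}$. This proves, in a stronger form, a conjecture of Braess and Hackbusch, and it is the counterpart for exponential sums of Stahl's theorem on rational approximation. For the spectral fractional Laplacian with Dirichlet, Neumann, or Robin conditions we obtain explicit, asymptotically optimal quadrature rules. Their exponential rate cannot be improved on any domain, even if times and weights are adapted to the datum.

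## 1. Introduction

The spectral fractional Laplacian is a convenient model of nonlocal diffusion in a bounded region, because it inherits local boundary conditions from the Laplacian. Its eigenfunctions are rarely known, so practical methods reduce it to a finite number of local problems. How many local problems a given accuracy requires is a basic question about these methods.

Two reductions are in common use. The first solves shifted elliptic problems and amounts to rational approximation of a power [3, 10]. Its limits are known. Stahl [13] proved that the best rational approximation of degree $N$ to $x^{s}$ on $[0,1]$ has error asymptotic to
$$4^{1+s}|\sin\pi s|\,e^{-2\pi\sqrt{sN}}.\tag{1.1}$$

The second uses the heat-semigroup formula [14]. Cusimano, del Teso, Gerardo-Giorda, and Pagnini [7] developed it into a finite element method for general domains and boundary conditions, and negative powers were treated in [8]. The rules of [7] use equally spaced times. The more accurate one needs of the order of $\epsilon^{-1/(2-s)}\log(1/\epsilon)$ values of the heat solution to reach accuracy $\epsilon$.

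Every rule of this second type is an approximation of a power by an exponential sum. The same problem underlies tensor methods for elliptic equations and separable expansions of the Coulomb kernel [2, 6]. In the model case of $1/x$ on $[1,\infty)$, Braess and Hackbusch [5] proved a bound $O(e^{-c\sqrt N})$ and conjectured from numerical evidence that the correct constant is $c=\pi\sqrt2$. The standard proved bound is $16e^{-\pi\sqrt N}$ [6], and extensive tables are given in [9]. Exponents of the conjectured form also occur in Widom's asymptotics for Hankel matrices [17]. To our knowledge the conjecture has remained open, and no analogue of (1.1) was known.

In the present paper we prove this analogue for all powers and all admissible power weights. We construct an explicit rule whose error oscillates with almost constant amplitude, so that one construction gives both the upper and the lower bound. A change of $o(\sqrt N)$ in the number of terms does not affect the leading constant. This leaves room to treat the smallest and largest times without solving an extremal problem exactly.

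Three ingredients come from earlier work. The contour representation of quadrature errors is classical [16], and so is the alternation argument [4]. A node density that tapers linearly on a logarithmic scale was identified in rational approximation and quadrature in [15, 11]. The main new ingredient is a quadrature kernel built from the Bessel function $K_{i\nu}$, which resolves the endpoint $x=1$ and can be combined with such a taper.

**Organization of the paper.** Section 2 fixes the setting. Section 3 states and proves the asymptotic formula. Section 4 applies it to the fractional Laplacian, and Section 5 contains our conclusions.

## 2. Definitions and concepts

### 2.1. Notations and functional setting

Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. Let $\mathcal L=-\Delta_{\mathcal B}$ be the Laplacian with homogeneous Dirichlet, Neumann, or Robin conditions, the Robin coefficient being positive and bounded. In the Neumann case we restrict $\mathcal L$ to functions of mean zero.

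We write $(\lambda_i,\varphi_i)$ for the orthonormal eigenpairs and $\lambda_{\min}>0$ for the least eigenvalue. The norm of $L^2(\Omega)$ is $\|\cdot\|_0$, and $\|u\|_{\mathbb H^r}=\|\mathcal L^{r/2}u\|_0$. For $0<s<1$,
$$\mathcal L^su=\frac1{\Gamma(-s)}\int_0^\infty(e^{-t\mathcal L}u-u)\frac{dt}{t^{1+s}},\qquad \mathcal L^{-s}u=\frac1{\Gamma(s)}\int_0^\infty e^{-t\mathcal L}u\,\frac{dt}{t^{1-s}}.$$

### 2.2. Definition of the discrete operator

**Definition 2.1.** Let $\mathcal E_N$ be the set of sums $g(x)=\sum_{j=1}^N\beta_je^{-t_jx}$ with $\beta_j\in\mathbb R$ and $t_j\ge0$. A *heat-semigroup discretization with $N$ times* is an operator
$$\Theta_Nu=g(\mathcal L)u=\sum_{j=1}^N\beta_je^{-t_j\mathcal L}u,\qquad g\in\mathcal E_N .$$

The quadrature rules of [7] have this form, since $u$ is the value of the heat solution at $t=0$. By the spectral theorem, the norm of $\mathcal L^s-\Theta_N$ from $\mathbb H^r$ to $L^2$ is $\sup_i\lambda_i^{-r/2}|\lambda_i^s-g(\lambda_i)|$. We therefore study
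$$E_N(\alpha,\gamma)=\inf_{g\in\mathcal E_N}\ \sup_{x\ge1}\ x^\gamma\,|x^{-\alpha}-g(x)|.$$

### 2.3. Basics on exponential sums

We use the following form of de la Vallée Poussin's argument.

**Lemma 2.2.** *Let $g_0\in\mathcal E_{N'}$ and $J\ge N+N'+1$. Suppose that $x^\gamma(x^{-\alpha}-g_0(x))$ has alternating signs and modulus at least $\epsilon>0$ at points $0<x_1<\dots<x_J$. Then $\max_ix_i^\gamma|x_i^{-\alpha}-g(x_i)|\ge\epsilon$ for every $g\in\mathcal E_N$.*

*Proof.* Otherwise $g-g_0$ has at least $N+N'$ sign changes. By Rolle's theorem and induction, a nonzero element of $\mathcal E_{N+N'}$ has at most $N+N'-1$ real zeros. ∎

## 3. Main result

### 3.1. Assumptions

Throughout this section we assume:

$(A)$ $\ \alpha\in\mathbb R\setminus\{0,-1,-2,\dots\}$, $\ \gamma\in\mathbb R$, and $\delta:=\alpha-\gamma>0$.

The excluded values of $\alpha$ give polynomials. The condition $\delta>0$ says that the weighted function decays at infinity.

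### 3.2. Sharp asymptotics

**Theorem 3.1.** *Under $(A)$, $E_N(\alpha,\gamma)/E_N^*\to1$ as $N\to\infty$, where*
$$\boxed{\,E_N^*=\frac{2^{1+\delta}\sqrt{2\pi}}{|\Gamma(\alpha)|}\left(\frac{8\delta N}{e^2}\right)^{\frac\alpha2-\frac14}e^{-\pi\sqrt{2\delta N}}\,}\tag{3.1}$$

**Remark 1.** For uniform approximation of $1/x$ and $1/\sqrt x$ this gives
$$E_N(1,0)\sim4\sqrt{2\pi}\,(8/e^2)^{1/4}N^{1/4}e^{-\pi\sqrt{2N}},\qquad E_N(\tfrac12,0)\sim4e^{-\pi\sqrt N}.$$
The first formula contains the conjecture of [5].

### 3.3. Proof of Theorem 3.1

The construction has a large real parameter $\omega$, and we put $\nu=\omega/2$. It also has three fixed parameters $\varepsilon\in[0,1]$, $U\ge1$, and $b\in\mathbb R$. Unless stated otherwise, the constants $C,c>0$ and those implied by $O(\cdot)$ and $\asymp$ depend only on $\alpha,\gamma,\varepsilon,U,b$. We always take $\omega$ sufficiently large.

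#### 3.3.1. Intermediate results

On $\{0<\operatorname{Im}z<\pi\}\cup\{\operatorname{Re}z<0\}$ define, with principal branches,
$$p(z)=\sqrt{1-e^{2z}},\qquad\chi(z)=z+p(z)-\log(1+p(z)),\qquad S(z)=-ie^{i\omega\chi(z)}.$$
Then $\operatorname{Re}p>0$ and $\chi'=p$. As $\operatorname{Re}z\to-\infty$ we have $\chi(z)=z+1-\log2+O(|e^{2z}|)$. Set
$$W(z)=K_{i\nu}(\nu e^z),\qquad H(z)=-\frac{W(z-\pi i)}{2\cosh(\pi\nu)\,W(z)}.$$
The function $W$ is entire, is real on $\mathbb R$, and satisfies $W''=\nu^2(e^{2z}-1)W$.

**Lemma 3.2.**

(i) *$H(z)+\overline{H(\bar z)}=-1$. For fixed $\omega$, $H(z)=O(|\exp(\omega e^z)|)$ as $\operatorname{Re}z\to+\infty$ with $0\le\operatorname{Im}z\le\pi$.*

(ii) *$H=S\,(1+O(1/\omega))$ for $\pi/8\le\operatorname{Im}z\le7\pi/8$.*

(iii) *$H=\frac S{1-S}(1+O(1/\omega))$ if $\operatorname{Re}z\le-2\log\omega$, $\ 0\le\operatorname{Im}z\le7\pi/8$, and $|1-S|\ge1/2$.*

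(iv) *The poles of $H$ in $|\operatorname{Im}z|\le7\pi/8$ are the real zeros of $W$. They are simple and negative, with residues $\pi i/(2\cosh(\pi\nu)W'^2)$. Uniformly for $z\le-1$, the number of poles in $(z,\infty)$ is $-\omega\chi(z)/(2\pi)+O(\log\omega)$.*

*Proof.* We use the standard identities [1, Ch. 10]
$$W(z\mp\pi i)=e^{\mp\pi\nu}W(z)\pm\pi iI_{i\nu}(\nu e^z),\qquad K_{i\nu}=\frac{\pi(I_{-i\nu}-I_{i\nu})}{2i\sinh\pi\nu}.\tag{3.2}$$

(i) Adding the two connection formulas gives the identity. The growth bound follows from $K_{i\nu}(w)\sim\sqrt{\pi/(2w)}\,e^{-w}$, valid for $|\arg w|\le\pi$.

(ii) We apply the Liouville–Green theorem [12, Ch. 6, Thm. 11.1]. The solution that is recessive at the start of a path equals a constant times $p^{-1/2}e^{-i\nu\chi}$, with relative error at most $e^{\mathcal V/\nu}-1$, provided that $\operatorname{Re}(i\chi)$ is nonincreasing along the path. Here $\mathcal V=\int|p^{-1/2}(p^{-1/2})''|\,|dz|$.

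Go horizontally from $+\infty+\pi i/8$ to $\operatorname{Re}z+\pi i/8$, and then vertically to $z$. Monotonicity holds because $\operatorname{Im}p<0$ on the first piece and $\operatorname{Re}p>0$ on the second. The integrand of $\mathcal V$ is $O(e^{-|\operatorname{Re}z|})$, so $\mathcal V=O(1)$. At infinity $p\sim-ie^z$ and $i\chi=e^z-\pi/2+o(1)$. Hence
$$W(z)=\sqrt{\pi/(2\nu)}\,e^{-\pi\nu/2}e^{-\pi i/4}\,p(z)^{-1/2}e^{-i\nu\chi(z)}(1+O(1/\omega)).\tag{3.3}$$
Now $W(z-\pi i)=\overline{W(\bar z+\pi i)}$, $\ p(\bar z+\pi i)=\overline{p(z)}$, and $\chi(\bar z+\pi i)=\overline{\chi(z)}+\pi i$. Therefore $W(z-\pi i)/W(z)=ie^{\pi\nu}e^{i\omega\chi}(1+O(1/\omega))$, which proves (ii).

(iii) By (3.2), with $S_1=I_{i\nu}(\nu e^z)/I_{-i\nu}(\nu e^z)$,
$$H=\tanh(\pi\nu)\frac{S_1}{1-S_1}-\frac1{e^{\pi\omega}+1}.$$
The power series of $I_{\pm i\nu}$ and Stirling's formula $\arg\Gamma(1+i\nu)=\nu\log\nu-\nu+\pi/4+O(1/\nu)$ give $S_1=S(1+O(1/\omega))$. Since $|S|\asymp e^{-\omega\operatorname{Im}z}\ge e^{-7\pi\omega/8}$, the last term is negligible.

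(iv) Suppose that $W$ vanishes at a point with imaginary part $\theta$, where $0<|\theta|<\pi/2$. Multiply the differential equation by $\overline W$ and integrate along the horizontal half-line to the right. The imaginary part gives $\sin(2\theta)\int|e^zW|^2=0$, which is impossible. Together with (3.3), this shows that all zeros in the strip are real.

There are no zeros in $[0,\infty)$, because $W$ decays and $WW''\ge0$ there. By (3.2), the Wronskian of $W(z)$ and $W(z-\pi i)$ is $\pi i$. This gives simplicity and the residues.

On the negative axis define an angle $\psi$ by $\tan\psi=\nu pW/W'$. Then $\psi'=\nu p+(p'/p)\sin\psi\cos\psi$, and $\int_{-\infty}^{-1/\nu}|p'/p|=O(\log\omega)$. By Sturm's theorem there is at most one zero in $[-1/\nu,0]$. Since $\int_z^0p=-\chi(z)$, the count follows. ∎

We now introduce the taper. Put
$$a=\frac{2\delta}\pi,\qquad\sigma=\frac2\pi\Big(\gamma-\frac12-\varepsilon\Big),\qquad\omega_0=\sigma+a(1-\log2).$$
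Let $G$ be the inverse of $\rho\mapsto\rho-\sigma\log\rho$ near infinity. It is analytic for large $\operatorname{Re}\zeta$, with $G(\zeta)\sim\zeta$, $G'=1+O(1/|\zeta|)$, and $G''=O(|\zeta|^{-2})$. For $v=\xi+i\theta$ define
$$\rho(v)=G\big(\omega-\sigma\log\omega-a\log(1+e^{-v})\big),\qquad q(v)=\int_v^{+\infty}(\omega-\rho)-\frac b{1+e^v},$$
$$Z(v)=v+\frac{q(v)}\omega,\qquad\Psi(v)=H(Z(v)),\qquad t=\omega e^v,\qquad y=|t|=\omega e^\xi.$$
We work in $\mathcal D=\{\rho(\xi)\ge\rho_*,\ |\theta|\le3\pi/4\}$, where $\rho_*$ is a large constant depending only on $\alpha,\gamma$.

On the real axis $\rho$ increases to $\omega$. It satisfies $0<\rho'\le2a$, and $\rho'\ge a/4$ for $\xi\le0$. In $\mathcal D$,
$$\omega Z'(v)=\rho(\xi)+O(1).\tag{3.4}$$
Where $\rho(\xi)\le\omega/2$ we have $\xi\le-c\omega$, so the constant in (3.4) is independent of $b$ and $\rho_*$ there. We may thus assume $\operatorname{Re}(\omega Z')\ge\rho(\xi)/2$ in $\mathcal D$.

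For $\xi\ge0$, the function $q$ and its first three derivatives are $O(e^{-\xi})$. For $\xi\le0$ we have $q=O(1+\xi^2)$, $q'=O(1+|\xi|)$, and $q'',q'''=O(1)$.

**Lemma 3.3.**

(i) *The poles of $\Psi$ in $\mathcal D$ are real and simple. There is $\xi_*$ with $\rho_*\le\rho(\xi_*)\le\rho_*+1$ such that $\Psi=O(1)$ on the segment $[\xi_*,\xi_*+3\pi i/4]$. The number $N_\omega$ of poles in $(\xi_*,\infty)$ satisfies*
$$2\pi N_\omega=-\omega Z(\xi_*)-\omega(1-\log2)+O(\log\omega),\qquad8\delta N_\omega=(\omega-\omega_0)^2+O(\log\omega).\tag{3.5}$$

(ii) *Let $\Phi=\omega\chi+qp$. For $v\in\mathcal D$ with $\theta\ge\pi/4$,*
$$\Psi=-ie^{i\Phi}\big(1+O(1/\rho(\xi))\big),$$
$$\Phi'=\rho(\xi)+\omega(p-1)+O(1),\qquad\Phi''=\omega p'+O(1),\qquad\Phi'''=\omega p''+O(1).$$

(iii) *Let $Q(\xi)=\sqrt{1+e^{2\xi}}$. Then $\operatorname{Im}\Phi(\xi+\pi i/2)=\pi\rho(\xi)/2+O(1)$. For $\xi\le U$, with constants independent of $b$,*
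$$\operatorname{Im}\Phi(\xi+\pi i/2)=\frac\pi2\rho(\xi)+\frac{be^\xi}{Q(\xi)}+O(e^\xi)+O(\rho(\xi)^{-2}).$$

*Proof.* Integrating (3.4) vertically gives
$$\operatorname{Re}Z(v)=Z(\xi)+O(1/\omega),\qquad\omega\operatorname{Im}Z(v)=\theta(\rho(\xi)+O(1)),$$
and $\omega\operatorname{Im}Z\ge\theta\rho(\xi)/2$ for $\theta\ge0$. For $\xi\le0$ we have $\rho(\xi)=\omega+a\xi+O(\log\omega)$. The mean of $\rho$ over $[\xi,0]$ is therefore at least $\omega/2-O(\log\omega)$, and
$$\operatorname{Re}Z(v)\le\xi/3+O(1)\qquad(\xi\le0).\tag{3.6}$$

(i) The first assertion now follows from Lemma 3.2(iv). The interval on which $\rho_*\le\rho\le\rho_*+1$ has length at least $1/(2a)$. On it, $\omega\chi(Z)$ has derivative at least $\rho_*/3$. For large $\rho_*$ we can therefore choose $\xi_*$ with $S(Z(\xi_*))=-1$.

Then $S(Z(\xi_*+i\theta))=-\exp\big(-\theta(\rho(\xi_*)+O(1))\big)$, with a constant independent of $\rho_*$. For small $\theta$ this number has nonpositive real part. For the remaining $\theta$ its modulus is at most $1/2$, if $\rho_*$ is large. Lemma 3.2(iii) gives $\Psi=O(1)$ on the segment.

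The first formula in (3.5) is Lemma 3.2(iv). For the second, differentiation of the definition of $\rho$ gives $(\rho-\sigma)\rho'=a\rho/(1+e^\xi)$. Hence
$$\begin{aligned}-\omega Z(\xi_*)&=-\omega\xi_*-\int_{\xi_*}^\infty(\omega-\rho)\,d\xi+O(1)\\&=\int_{\xi_*}^\infty\frac{\rho\,d\xi}{1+e^\xi}+O(1)=\frac{\omega^2/2-\sigma\omega}a+O(1).\end{aligned}$$

(ii) If $\operatorname{Im}Z\ge\pi/8$, apply Lemma 3.2(ii). Otherwise $\rho(\xi)\le\omega/2+O(1)$, so $\operatorname{Re}Z\le-c\omega$ and $|S(Z)|\le2e^{-\pi\rho(\xi)/8}$, and Lemma 3.2(iii) applies. In both cases $\Psi=S(Z)(1+O(1/\rho(\xi)))$.

On the segment $[v,Z(v)]$ we have $p'=O(e^\xi)$ for $\xi\ge0$. By (3.6), $p'=O(e^{2\xi/3})$ there for $\xi\le0$. Taylor's formula gives
$$\omega\chi(Z)-\Phi=O\big(\omega^{-1}|q|^2\max|p'|\big)=O(1/\omega).$$
The formulas for the derivatives hold because $q(p-1)$ and its first three derivatives are bounded.

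(iii) On the line $\theta=\pi/2$ we have $p=Q$ and $\operatorname{Im}\chi=\pi/2$. Therefore
$$\operatorname{Im}\Phi=\frac{\pi\omega}2+Q\int_0^{\pi/2}\big(\operatorname{Re}\rho(\xi+i\theta)-\omega\big)d\theta+\frac{be^\xi}Q.$$
For $\xi\ge0$ this is $\pi\omega/2+O(1)$. For $\xi\le U$, use $\log(1+e^{-v})=-v+O(e^\xi)$ and Taylor's formula for $G$ to get $\operatorname{Re}\rho(v)=\rho(\xi)+O(e^\xi)+O(\rho(\xi)^{-2})$. Finally, $(Q-1)(\omega-\rho)=O(e^\xi)$ in this range. ∎

From now on $\rho$ means $\rho(\xi)$. The following functions locate the saddle point of the error integral:
$$P=\rho+\omega(Q-1),\qquad X=P/y,\qquad D=P-P'=\rho-\rho'-\omega+\omega/Q.$$
For $\xi\ge0$ we have $D\asymp\omega e^{-\xi}$. For $\xi\le U+1$ we have $D\asymp P\asymp\rho$, as one sees by treating $\xi\ge-\sqrt\omega$ and $\xi<-\sqrt\omega$ separately. Also $P'\ge c$ everywhere.

Since $(\log X)'=-D/P$, the function $X$ decreases to $1$. In particular $y\le P$. Moreover,
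$$(\log X)'\asymp-1\quad(\xi\le U+1),\qquad X(U)=\sqrt{1+e^{-2U}}+o(1).\tag{3.7}$$

Put $B_\omega=\omega^{\alpha-1/2}e^{-\pi\omega/2}$ and $A(\xi)=B_\omega(\rho/\omega)^\varepsilon$. The definition of $\rho$ is equivalent to
$$y^\alpha e^{-\pi\rho/2}=A(\xi)\,y^\gamma\rho^{1/2-\gamma}(1+e^\xi)^\delta.\tag{3.8}$$
In particular, $t_*:=\omega e^{\xi_*}$ satisfies $t_*^\delta\asymp A(\xi_*)$.

We use two paths, depending on a small constant $\phi_0\in(0,\pi/4]$. Both begin with the vertical segment from $\xi_*$ to $\xi_*+i(\pi/2+\phi_0)$.

- The path $\mathcal C$ continues horizontally to infinity.
- Given $\xi_0\in[\xi_*+1,U]$, put $x=X(\xi_0)$ and $d=\xi-\xi_0$. The path $\mathcal C_x$ continues along $\theta=\pi/2-\phi_0\max\{-1,\min\{1,d\}\}$.

The two paths coincide for $d\le-1$.

**Lemma 3.4.** *If $\phi_0$ is small enough, then away from the vertical segment*
$$|t^\alpha\Psi|\le Cy^\alpha e^{-\pi\rho/2}e^{-cP}\quad\text{on }\mathcal C,$$
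$$|t^\alpha\Psi e^{-xt}|\le Cy^\alpha e^{-\pi\rho/2}\exp\big(-c\min\{1,d^2\}\max\{P,xy\}\big)\quad\text{on }\mathcal C_x.$$

*Proof.* Write $\theta=\pi/2+\phi$. The function $\operatorname{Re}p$ is even in $\phi$, with second derivative $O(e^\xi)$. Hence $\operatorname{Re}\Phi'=P+O(\phi^2y+1)$. Integrating in $\phi$ and using Lemma 3.3 gives
$$|\Psi|\le C\exp\big(-\pi\rho/2-\phi P+C|\phi|^3y\big).$$
The first bound follows because $y\le P$.

For the second, $|e^{-xt}|=e^{xy\sin\phi}$, so the exponent becomes $-\pi\rho/2-\phi(P-xy)+O(|\phi|^3xy)$. Since $P/(xy)=X(\xi)/X(\xi_0)$, (3.7) shows that $P-xy$ has the sign of $\phi$, and that
$$|P-xy|\ge c\min\{1,|d|\}\max\{P,xy\}.$$
For small $\phi_0$ this term absorbs the cubic one. ∎

#### 3.3.2. The quadrature rule and its error

Let $v_j$, $1\le j\le N_\omega$, be the poles of $\Psi$ in $(\xi_*,\infty)$. Define
$$t_j=\omega e^{v_j},\qquad\beta_j=-2\pi i\,t_j^\alpha\operatorname{Res}_{v_j}\Psi=\frac{\pi^2t_j^\alpha}{\cosh(\pi\nu)\,W'(Z(v_j))^2Z'(v_j)}>0.\tag{3.9}$$
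For $x=X(\xi_0)>1$ we have
$$\sum_j\beta_je^{-t_jx}-\int_{t_*}^\infty t^{\alpha-1}e^{-xt}\,dt=2\operatorname{Re}\int_{\mathcal C_x}t^\alpha e^{-xt}\Psi\,dv.\tag{3.10}$$
To see this, deform $\mathcal C_x$ to the real axis, passing above the poles, and use $2\operatorname{Re}\Psi=-1$ there. The deformation is allowed at infinity by Lemma 3.2(i), because $\omega e^Z=t+O(1)$ and $x>1$.

A bounded number of further terms takes care of the times below $t_*$. Let $m$ be the least nonnegative integer with $m+\gamma>0$. Write $e^{-z}=T(z)+R(z)$, where $T(z)=\sum_{k<m}(-z)^k/k!$. Then $|R(z)|\le|z|^m\max\{1,|e^{-z}|\}$. For $0\le k<m$ set
$$M_k=\frac{t_*^{\alpha+k}}{\alpha+k}-2\operatorname{Re}\int_{\mathcal C}t^{\alpha+k}\Psi\,dv.$$
Here $\gamma+k\le0$, so (3.8) gives $y^{\alpha+k}e^{-\pi\rho/2}\le Ct_*^{\alpha+k}P^C$. Lemmas 3.3(i) and 3.4, together with $P'\ge c$, yield $M_k=O(t_*^{\alpha+k})$.

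The Vandermonde system $\sum_{l=1}^m\tilde\beta_l(lt_*)^k=M_k$, $0\le k<m$, therefore has a solution with $\tilde\beta_l=O(t_*^\alpha)$. Our approximation of $f(x):=\Gamma(\alpha)x^{-\alpha}$ is
$$g_\omega(x)=\sum_{j=1}^{N_\omega}\beta_je^{-t_jx}+\sum_{l=1}^m\tilde\beta_le^{-lt_*x}\ \in\mathcal E_{N_\omega+m}.\tag{3.11}$$

**Proposition 3.5.** *For $\xi\in[\xi_*+1,U]$ and $x=X(\xi)$,*
$$x^\gamma(g_\omega(x)-f(x))=2\sqrt{2\pi}\,A(\xi)e^{\mu(\xi)}\big(\cos\vartheta(\xi)+O(\rho^{-1/2})\big).\tag{3.12}$$
*Here*
$$\vartheta(\xi)=\operatorname{Re}\Phi(\xi+\pi i/2)-P(\xi)+\frac{\pi\alpha}2-\frac{3\pi}4,\qquad\Big|\mu(\xi)+\frac{be^\xi}{Q(\xi)}\Big|\le C_Ue^\xi,$$
*and $C_U$ is independent of $b$. For $x\ge X(\xi_*+1)$,*
$$x^\gamma|g_\omega(x)-f(x)|\le C\omega^{-\varepsilon}B_\omega.\tag{3.13}$$

*Proof.* Let $x=X(\xi_0)$, $\rho_0=\rho(\xi_0)$, and $A_0=A(\xi_0)$. Since $\alpha+m>0$, analytic continuation of Euler's integral gives
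$$f(x)=\int_{t_*}^\infty t^{\alpha-1}e^{-xt}dt+\sum_{k<m}\frac{(-x)^kt_*^{\alpha+k}}{k!\,(\alpha+k)}+\int_0^{t_*}t^{\alpha-1}R(xt)\,dt.$$
By (3.10) and the choice of the $\tilde\beta_l$, we obtain $g_\omega-f=I_S+I_M+I_\infty$, where
$$\begin{aligned}I_S&=\sum_l\tilde\beta_lR(xlt_*)-\int_0^{t_*}t^{\alpha-1}R(xt)\,dt+2\operatorname{Re}\int_{\mathcal C,\ d\le-1}t^\alpha R(xt)\Psi\,dv,\\I_M&=2\operatorname{Re}\int_{\mathcal C_x,\ |d|\le1}t^\alpha e^{-xt}\Psi\,dv,\\I_\infty&=2\operatorname{Re}\int_{\mathcal C_x,\ d\ge1}t^\alpha e^{-xt}\Psi\,dv-2\operatorname{Re}\int_{\mathcal C,\ d\ge-1}t^\alpha T(xt)\Psi\,dv.\end{aligned}$$
We have $xy=P(\xi_0)e^d\asymp\rho_0e^d$. Thus (3.8) implies
$$x^\gamma y^\alpha e^{-\pi\rho/2}\le CA_0\,\rho_0^CP^Ce^{\gamma d}.\tag{3.14}$$
The factor $P^C$ will be absorbed by the exponentials in Lemma 3.4.

*Singular part.* Since $\rho'\le2a$, we have $xt_*\asymp\rho_0e^{\xi_*-\xi_0}\le Ce^{-c\rho_0}$. The first two terms of $I_S$, and the integral over the vertical segment, are $O(t_*^\alpha(xt_*)^m)$. After multiplication by $x^\gamma$ they are
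$$O\big(t_*^\delta(xt_*)^{m+\gamma}\big)=O(A_0e^{-c\rho_0}).$$
On the horizontal part, $|R(xt)|\le(xy)^m|e^{-xt}|$. By Lemma 3.4 and (3.14), the integrand multiplied by $x^\gamma$ is at most $CA_0\rho_0^Ce^{(m+\gamma)d}e^{-c\rho}$. As $\rho\ge\rho_0-2a|d|$ and $m+\gamma>0$, its integral is also $O(A_0e^{-c\rho_0})$.

*Tail.* After multiplication by $x^\gamma$, the first integrand of $I_\infty$ is at most $CA_0\rho_0^Ce^{\gamma d}\exp(-c\rho_0e^d)$. In the second, $e^{\gamma d}|T(xt)|\le C\rho_0^m$, because $\gamma+k\le0$ for $k<m$. That integrand is therefore at most $CA_0\rho_0^Ce^{-cP}$. Using $P'\ge c$ and $P(\xi_0-1)\asymp\rho_0$, we obtain $x^\gamma I_\infty=O(A_0e^{-c\rho_0})$.

*Middle part.* Let $v_0=\xi_0+\pi i/2$ and $F=i\Phi-xt$. Lemma 3.3(ii) gives
$$F'(v_0)=O(1),\qquad F''(v_0)=-iD(\xi_0)+O(1),$$
and $F'''=O(\rho_0)$ on the segment $v=v_0+(1-i\phi_0)d$, $|d|\le1$. Thus
$$F(v)-F(v_0)=-\tfrac i2D(\xi_0)(v-v_0)^2+O(|d|+\rho_0|d|^3).$$
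By Lemma 3.4, the integrand is bounded by $C|t^\alpha e^F|_{v=v_0}\,e^{-c\rho_0d^2}$. Use the expansion for $|d|\le\rho_0^{-1/3}$ and this bound for the other values of $d$. The Gaussian integral equals $e^{-\pi i/4}\sqrt{2\pi/D(\xi_0)}$. With all functions evaluated at $\xi_0$, we get
$$I_M=2\sqrt{2\pi/D}\;y^\alpha e^{-\operatorname{Im}\Phi(v_0)}\big(\cos\vartheta+O(\rho_0^{-1/2})\big).$$
By (3.8), the amplitude multiplied by $x^\gamma$ is
$$2\sqrt{2\pi}\,A_0\,(P/\rho)^\gamma(\rho/D)^{1/2}(1+e^{\xi_0})^\delta e^{\pi\rho/2-\operatorname{Im}\Phi(v_0)}.$$
We have $\log(P/\rho)=O(e^{\xi_0})$ and $\log(D/\rho)=O(e^{\xi_0}+1/\rho_0)$, and neither quantity depends on $b$. Lemma 3.3(iii) now gives (3.12).

*Large $x$.* Let $x_*=X(\xi_*+1)\asymp1/t_*$. By (3.12) and the bound on the $\tilde\beta_l$, we have $\sum_j\beta_je^{-t_jx_*}\le Ct_*^\alpha$. The $\beta_j$ are positive and all times are at least $t_*$. Hence $|g_\omega(x)|\le Ct_*^\alpha e^{-xt_*}$ for $x\ge x_*$. In this range both $x^\gamma g_\omega$ and $x^\gamma f$ are $O(t_*^\delta)=O(\omega^{-\varepsilon}B_\omega)$. ∎

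#### 3.3.3. Proof of the main result

*Proof of Theorem 3.1.* Given $N$ and a fixed real number $\eta$, choose
$$\omega=\sqrt{8\delta N}+\omega_0+\eta.$$
Note that $\pi\omega_0/2=\alpha-\frac12-\delta\log2-\varepsilon$. By (3.5) and (3.1),
$$N_\omega=N+\frac{\eta\omega}{4\delta}+O(\log\omega),\qquad\frac{2\sqrt{2\pi}\,B_\omega}{|\Gamma(\alpha)|}=(1+o(1))\,e^{\varepsilon-\pi\eta/2}E_N^*.\tag{3.15}$$

*Upper bound.* Take $\varepsilon>0$, $\eta=-\varepsilon$, and $b=C_UQ(U)$, so that $\mu\le0$. For large $N$ we have $g_\omega\in\mathcal E_N$. The supremum of $(\rho/\omega)^\varepsilon(1+C\rho^{-1/2})$ over $\rho_*\le\rho\le\omega$ tends to $1$. Proposition 3.5 therefore gives
$$\sup_{x\ge X(U)}x^\gamma|g_\omega-f|\le(2\sqrt{2\pi}+o(1))B_\omega.$$
Approximating $x^{-\alpha}$ on $[1,\infty)$ by $X(U)^\alpha g_\omega(X(U)x)/\Gamma(\alpha)$, we obtain
$$\limsup_{N\to\infty}E_N/E_N^*\le(1+e^{-2U})^{\delta/2}e^{(1+\pi/2)\varepsilon}.$$
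Now let $\varepsilon\to0$ and $U\to\infty$.

*Lower bound.* Take $\varepsilon=0$, $\eta=2\delta e^{-U}$, and $b=-C_UQ(U)$, so that $\mu\ge0$. Define $\xi_1$ by $\rho(\xi_1)=\omega^{1/4}$. On $[\xi_1,U]$ the remainder in (3.12) tends to zero uniformly.

Since $\operatorname{Im}q'=O(1)$, we have $\operatorname{Re}q(\xi+\pi i/2)=q(\xi)+O(1)$. For $\xi\le U$ this gives
$$\vartheta(\xi)=-\omega\operatorname{arsinh}(e^{-\xi})+q(\xi)+\omega-\rho(\xi)+O(1).$$
Consequently $\vartheta(U)\ge-\omega e^{-U}-O(1)$, while
$$\vartheta(\xi_1)=\omega Z(\xi_1)+\omega(1-\log2)+O(\omega^{1/4})=-2\pi N_\omega+O(\omega^{1/2}).$$
The last step uses (3.5) and $\omega(Z(\xi_1)-Z(\xi_*))=O(\omega^{1/2})$.

As $\xi$ increases from $\xi_1$ to $U$, the phase $\vartheta$ therefore passes successively through at least
$$2N_\omega-\omega e^{-U}/\pi-O(\omega^{1/2})$$
consecutive multiples of $\pi$. By (3.15), $N_\omega-N=\omega e^{-U}/2+O(\log\omega)$. Since $1/2>1/\pi$, the number of these multiples is at least $N+N_\omega+m+3$ for large $N$.

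At the corresponding points $x=X(\xi)\ge1$, the error (3.12) alternates in sign and has modulus at least $(2\sqrt{2\pi}-o(1))B_\omega$. Lemma 2.2, applied to $g_\omega/\Gamma(\alpha)$, and (3.15) give
$$\liminf_{N\to\infty}E_N/E_N^*\ge\exp(-\pi\delta e^{-U}).$$
Letting $U\to\infty$ completes the proof. ∎

The lower bound is stable under perturbations of the points. We need this because the spectrum of $\mathcal L$ is discrete.

**Proposition 3.6.** *There is $c>0$ with the following property. For large $N$ there are $J\le3N$ points $x_i\ge1$ such that any $x_i'$ with $|x_i'/x_i-1|\le cN^{-1/2}$ are distinct and satisfy*
$$\max_i(x_i')^\gamma|(x_i')^{-\alpha}-g(x_i')|\ge cE_N^*\qquad\text{for every }g\in\mathcal E_N.$$

*Proof.* Use the construction for the lower bound with $U=1$. Discard the first and last alternation points, and keep $J=N+N_\omega+m+1$ consecutive ones. By Lemma 3.3(ii), $\vartheta'=O(\omega)$. By (3.7), a relative change of $x_i$ by $c/\omega$ therefore changes $\vartheta$ by at most $\pi/4$, if $c$ is small.

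The points keep their order, the errors keep their signs, and the moduli remain at least $cB_\omega$. Apply Lemma 2.2. ∎

## 4. Optimal discretization of the fractional Laplacian

In this section $s\in(-1,1)\setminus\{0\}$, $r\ge0$, and $r>2s$. We take $\alpha=-s$ and $\gamma=-r/2$ in (3.1). Then $\delta=r/2-s$ and
$$E_N^*=\frac{2^{1+\delta}\sqrt{2\pi}}{|\Gamma(-s)|}\left(\frac{8\delta N}{e^2}\right)^{-\frac s2-\frac14}e^{-\pi\sqrt{(r-2s)N}}.$$

**Theorem 4.1.**

(a) *Let $\lambda_0>0$. There are times and weights, depending only on $N,s,r,\lambda_0$, such that*
$$\|\mathcal L^su-\Theta_Nu\|_0\le(1+o(1))\,\lambda_0^{-\delta}E_N^*\,\|u\|_{\mathbb H^r}$$
*for all domains and boundary conditions with $\lambda_{\min}\ge\lambda_0$. The term $o(1)$ depends only on $N,s,r$. No sequence of rules valid for all these operators achieves a constant smaller than $1$.*

(b) *Fix any domain and any of the three boundary conditions. There is $c>0$ such that, for every large $N$, some $u$ with $\|u\|_{\mathbb H^r}=1$ satisfies*
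$$\inf_{t_j\ge0,\ \beta_j\in\mathbb R}\Big\|\mathcal L^su-\sum_{j=1}^N\beta_je^{-t_j\mathcal L}u\Big\|_0\ge c\,N^{-\delta-1/2}E_N^*.$$

*Proof.* (a) Take $g\in\mathcal E_N$ from Theorem 3.1 and set $\Theta_N=\lambda_0^sg(\mathcal L/\lambda_0)$. The bound follows from the spectral theorem. Every $\lambda\ge\lambda_0$ is the first Dirichlet eigenvalue of some ball. A rule valid for all balls with $\lambda_{\min}\ge\lambda_0$ therefore has error constant at least $\lambda_0^{-\delta}E_N(\alpha,\gamma)$.

(b) Fix a nonzero $\zeta\in C_c^\infty(\Omega)$ and a unit vector $\mathbf e$. For $\lambda\ge1$, the function $w(\mathbf x)=\zeta(\mathbf x)e^{i\sqrt\lambda\,\mathbf e\cdot\mathbf x}$ satisfies the boundary condition, and $\|(-\Delta-\lambda)w\|_0\le C\sqrt\lambda\,\|w\|_0$. Hence every large $\lambda$ lies within $C\sqrt\lambda$ of an eigenvalue of $\mathcal L$.

Let $\Lambda=C'N$ with $C'$ large. Then there are eigenvalues $\Lambda x_i'$, $1\le i\le J$, with $x_i'$ as in Proposition 3.6. Denote corresponding normalized eigenfunctions by $\varphi_{(i)}$, and put
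$$u=J^{-1/2}\sum_{i=1}^J(\Lambda x_i')^\gamma\varphi_{(i)}.$$
Then $\|u\|_{\mathbb H^r}=1$. For every $g\in\mathcal E_N$,
$$\|\mathcal L^su-g(\mathcal L)u\|_0\ge J^{-1/2}\Lambda^{-\delta}\max_i(x_i')^\gamma\big|(x_i')^{-\alpha}-\Lambda^\alpha g(\Lambda x_i')\big|.$$
Since $\Lambda^\alpha g(\Lambda\,\cdot)\in\mathcal E_N$, Proposition 3.6 gives the result. ∎

**Remark 2.** The upper bound in (a) holds for every self-adjoint operator bounded below by $\lambda_0$. By the min–max principle, this includes every conforming finite element discretization of $\mathcal L$. The same times and weights therefore work on all meshes, with the norms defined by the discrete operator.

## 5. Conclusions

On every domain, and for each of the three boundary conditions, computing $\mathcal L^su$ to accuracy $\epsilon$ on the unit ball of $\mathbb H^r$ requires
$$N=(1+o(1))\,\frac{\log^2(1/\epsilon)}{\pi^2(r-2s)}$$
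values of the heat solution, and this many suffice. Adapting the times and weights to $u$ does not change the count. The cases $r=2$ and $r=4$ correspond to the regularity assumptions of the two quadrature rules in [7].

For the fractional Poisson problem with data in $L^2$, the optimal exponent is $\pi\sqrt{2|s|N}$, compared with $2\pi\sqrt{|s|N}$ in (1.1). An optimal heat-semigroup rule thus needs asymptotically twice as many terms as an optimal rational rule.

These results concern real times, and they count values of the heat solution rather than the work needed to compute them. We have not determined the best constant for complex times, nor the exact power of $N$ for a fixed domain.
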